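# Bose–Einstein condensation of hard-core lattice Bosons away from half filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the nearest-neighbour hard-core Bose gas on $\mathbb Z^d$, $d\ge3$, spontaneously breaks the gauge symmetry at every density in an interval around $1/2$. At each of these densities we obtain a ground state with off-diagonal long-range order. Reflection positivity gives condensation at the single density $1/2$ and fails at all others. Our result allows a nearest-neighbour repulsion up to the Heisenberg point, and so establishes canted Néel order for the spin-$\frac12$ Heisenberg antiferromagnet in a weak uniform magnetic field. The main tool is an infrared bound that needs neither reflection positivity nor weak coupling. It is deduced from the real stability of the ground state wave function.

## 1. Introduction

Adams and Vogel [AV] represent the one-particle reduced density matrix of a lattice Bose gas through Bosonic loop measures. The question behind their work is whether this matrix has off-diagonal long-range order when the particles interact.

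The basic strongly interacting example is the hard-core gas of Matsubara and Matsuda [MM]. It condenses when exactly half of the sites are occupied [DLS, KLS2, KK]. The proof rests on a reflection that exchanges particles and holes. Any change of the chemical potential destroys this symmetry, and the restriction to half filling is a well-known limitation of the theory [ALSSY, LSSY]. In this work we remove it for ground states in dimensions $d\ge3$, on an interval of densities.

### 1.1. Notation and set up

Fix $d\ge3$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, and put $V=L^d$. Wave functions are functions of the set $X\subset\Lambda$ of occupied sites. Define
$$(a_x\Psi)(X)=\mathbf 1\{x\notin X\}\,\Psi(X\cup x),\qquad n_x=a_x^*a_x,\qquad N=\sum_xn_x .$$
The Hamiltonian is
$$H=-\sum_{\{x,y\}}(a_x^*a_y+a_y^*a_x)+\lambda\sum_{\{x,y\}}(n_x-\tfrac12)(n_y-\tfrac12)-\mu N-h\sum_x(a_x+a_x^*),\tag{1.1}$$
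where $\{x,y\}$ runs over the edges, $|\lambda|\le2$ and $0<h\le1$. The pure hard-core gas is $\lambda=0$, and half filling is $\mu=0$. The field $h$ selects a phase and is removed in the end.

By the Perron–Frobenius theorem, $H$ has a unique normalised ground state $\Psi>0$. We write $E$ for its energy and $\langle\cdot\rangle$ for expectations in it. The density and the order parameter are
$$\rho=\langle n_x\rangle,\qquad m=\langle a_x\rangle>0 .$$
Put $a(f)=\sum_xf(x)a_x$ and $a^*(f)=\sum_xf(x)a_x^*$. For $1\le w\le L$ let $f_w$ be the uniform probability distribution on $\{0,\dots,w-1\}^d$, and set
$$\gamma_w=\|(a(f_w)-m)\Psi\|^2=\sum_{x,y}f_w(x)f_w(y)\big(\langle a_x^*a_y\rangle-m^2\big).$$

### 1.2. Overview

Section 2 contains the results, and Section 3 relates them to earlier work. All proofs are in Section 4.

The central statement is Theorem 2.3, which upgrades slow decay of $\gamma_w$ to the decay predicted by spin-wave theory. Real stability shows that a cube into which no particle can be inserted cheaply is extremely rare (Section 4.1). Together with a surgery on paths, this bounds all moments of the local ratios of $\Psi$ (Section 4.2). A Sobolev estimate for the inserted particle then gives the infrared bound (Section 4.3).

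Because the exponent improves, only finitely many scales have to be controlled by other means (Section 4.4). A continuity argument in $h$ completes the proof (Section 4.5).

## 2. Results

### 2.1. Condensation away from half filling

**Theorem 2.1 (Condensation).** *There are $\delta,h_0,m_0,c>0$ and $C,L_0<\infty$, depending only on $d$, such that the following holds. If*
$$-\delta\le\lambda\le2,\qquad|\mu|\le\delta,\qquad L\ge L_0,\qquad L^{-2}\le h\le h_0,$$
*then*
$$m\ge m_0\qquad\text{and}\qquad\gamma_w\le Cw^{1-d}\quad\text{for }1\le w\le L.\tag{2.1}$$
*Moreover $\partial\rho/\partial\mu\ge c$, so that every density with $|\rho-\frac12|\le c\delta$ is attained.*

In particular, the constant orbital has occupation $V^{-1}\sum_{x,y}\langle a_x^*a_y\rangle\ge m_0^2V$, uniformly as $L\to\infty$ and then $h\downarrow0$.

**Remark (The antiferromagnet in a field).** Write $a_x^*=S^1_x+iS^2_x$ and $n_x=S_x^3+\frac12$, and rotate the odd sublattice by $\pi$ about the third axis. For $\lambda=2$, (1.1) becomes, up to a constant,
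$$2\sum_{\{x,y\}}\mathbf S_x\cdot\mathbf S_y-\mu\sum_xS^3_x-2h\sum_x(-1)^xS^1_x ,$$
where $(-1)^x$ is the sublattice sign. For $0<|\mu|\le\delta$, Theorem 2.1 gives a non-zero magnetisation along the field together with a spontaneous staggered magnetisation perpendicular to it. $\diamond$

Near $\lambda=-2$ the same method reaches every density, with no input from reflection positivity.

**Theorem 2.2 (Arbitrary density).** *For every $\rho\in(0,1)$ there are $\delta,h_0,m_0>0$ and $C,L_0<\infty$ such that (2.1) holds whenever $-2\le\lambda\le-2+\delta$, $L\ge L_0$, $L^{-2}\le h\le h_0$, and $\mu$ is chosen so that the density is $\rho$.*

### 2.2. An infrared bound without reflection positivity

**Theorem 2.3 (Self-improvement).** *Let $\alpha>1$ and $K,M,m_0>0$. There is $C=C(d,\alpha,K,M,m_0)$ with the following property. Suppose that $|\lambda|\le2$, $|\mu|\le M$, $L^{-2}\le h\le1$, and*
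$$m\ge m_0,\qquad\gamma_w\le Kw^{-\alpha}\quad\text{for }1\le w\le L.\tag{2.2}$$
*Then $\gamma_w\le Cw^{1-d}$ for $1\le w\le L$.*

### 2.3. The infinite volume limit

**Corollary 2.4 (Off-diagonal long-range order).** *Let $(\lambda,\rho)$ be covered by Theorem 2.1 or Theorem 2.2. There is a translation and gauge invariant state $\omega$ on $\mathbb Z^d$ of density $\rho$ which minimises the energy density at $h=0$ among translation invariant states of that density, and which satisfies*
$$\omega(a_x^*a_y)\ge m_0^2\qquad\text{for all }x,y\in\mathbb Z^d .$$

**Remark (Scope).** The results concern zero temperature, and $\delta$ is obtained by compactness. Condensation is proved in Bogoliubov's sense, with a field that vanishes in the limit. We make no claim about the $N$-particle ground state on the torus at $h=0$. For $\lambda=0$ we do not cover all densities. $\diamond$

## 3. The physical background

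### 3.1. Hard-core Bosons and loops

At $h=0$, (1.1) is the Hamiltonian of [AV, Section 3.1] with pair potential $v(0)=\infty$, $v(1)=\lambda$, up to the boundary condition and a shift of $\mu$. Its Gibbs state is therefore an interacting gas of Bosonic loops. The field $h$ adds open paths, with a factor $h$ for each endpoint. We study the limit $\beta\to\infty$, in which $\langle a_x^*a_y\rangle$ is the relative weight of one additional path between $x$ and $y$.

### 3.2. Earlier work and discussion

Long-range order at $\mu=0$ is due to Dyson, Lieb and Simon [DLS], Kennedy, Lieb and Shastry [KLS1, KLS2], and Kubo and Kishi [KK]; see the survey [BU]. Koma and Tasaki [KT] deduce symmetry breaking from it. The work [ALSSY] adds a staggered potential, and [CWNSK] treats the square-lattice antiferromagnet. All of these results require half filling.

Recent preprints of OpenAI prove condensation for dilute hard spheres in the continuum [O1, O2] and spontaneous magnetisation of the isotropic Heisenberg ferromagnet [O3]. The former need a small gas parameter, and the latter corresponds to the point $\lambda=-2$. In Theorem 2.1 neither the density nor the interaction is small. As in [PO] and [O1], we study condensation by inserting one particle into a fixed configuration of the others.

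Several of our ingredients are known.

- Lemma 4.1(a) is a form of the quantum Lee–Yang theorem of Asano [As] and Suzuki and Fisher [SF], proved in the manner of [BBL]. Ground states with this property are studied in [WBGL, RT, BGLW, We], where it leads to spectral gaps of order $h$.
- Inequality (4.3) is a Szász inequality. Its derivation from a determinantal representation follows Knese [Kn]. Newman's Gaussian bounds [Ne] are an antecedent.
- The sum rule in Section 4.4 is that of [KLS1, KK].
- The final continuity argument is of the kind used in the lace expansion [Sl].

The new steps are the passage from (4.3) to a tail bound for particle insertion, and the use of that bound to prove Theorem 2.3.

## 4. Proofs

We write $\mathbb P(X)=\Psi(X)^2$, with expectation $\mathbb E$ and norms $\|\cdot\|_p$. The unmarked norm is the $\ell^2$ norm. The configuration $X^{xy}$ is $X$ with the contents of $x$ and $y$ exchanged, and $X^b=X^{xy}$ for an edge $b=\{x,y\}$. Put
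$$R_A(X)=\frac{\Psi(X\triangle A)}{\Psi(X)},\qquad\varphi_x=\mathbf 1\{x\notin X\}R_x,\qquad\varphi(f)=\sum_xf(x)\varphi_x ,$$
where $R_x=R_{\{x\}}$. In Sections 4.1–4.3, the constants $c,C$ depend only on the parameters of Theorem 2.3 and on the order of a moment. We may assume $\alpha\le2$.

### 4.1. Stability and particle insertion

A polynomial is *stable* if it does not vanish when all variables have positive imaginary part. We use four facts.

- **(S1)** Differentiation, real specialisation, positive rescaling, identification of variables and limits of bounded degree send stable polynomials to stable polynomials or to zero [BB1].
- **(S2)** The same holds for a linear map $T$ on multi-affine polynomials in $z$ whose symbol $T[\prod_i(z_i+\zeta_i)]$ is stable in $(z,\zeta)$ [BB1].
- **(S3)** A real stable multi-affine $q$ satisfies $\partial_iq\,\partial_jq\ge q\,\partial_i\partial_jq$ at all real points [Br].
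- **(S4)** A real stable polynomial $q(s,t)$ of degree $n$ equals $\pm\det(C+sA+tB)$ for real symmetric $n\times n$ matrices with $A,B\ge0$ [HV, BB2].

Let $\widehat\Psi(z)=\sum_X\Psi(X)\prod_{x\in X}z_x$. Then $(e^{a(u)}\Psi)(X)=\partial^X\widehat\Psi(u)$, and hence
$$Z(u,v):=\langle e^{a^*(v)}e^{a(u)}\rangle=\sum_X\partial^X\widehat\Psi(u)\,\partial^X\widehat\Psi(v).$$

**Lemma 4.1.** *(a) The polynomials $\widehat\Psi(z)$ and $Z(u,-v)$ are stable.*

*(b) For all $x,y$ we have $\langle a_xa_y\rangle\le m^2\le\langle a_x^*a_y\rangle$. For $x\ne y$, and with an absolute constant $C$,*
$$|\langle n_xn_y\rangle-\rho^2|\le C\big(m+\langle a_x^*a_y\rangle\big).\tag{4.1}$$

*Proof.* (a) The constant wave function $1$ has the stable polynomial $\prod_x(1+z_x)$, and $\Psi$ is the limit of $e^{-\beta H}1$ after normalisation. By Trotter's formula and (S1), it suffices to check (S2) for the one-site and the two-site factors.

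A one-site factor is a real $2\times2$ matrix $T$ with positive determinant. Its symbol vanishes only at $\zeta=-(T_{11}z+T_{01})/(T_{10}z+T_{00})$. This point lies in the lower half-plane when $\operatorname{Im}z>0$.

The factor of an edge, for a time step $t>0$, has symbol proportional to
$$Q=z_1z_2+\zeta_1\zeta_2+A(z_1\zeta_2+z_2\zeta_1)+B(z_1\zeta_1+z_2\zeta_2),$$
with $A=e^{t\lambda/2}\cosh t$ and $B=e^{t\lambda/2}\sinh t$. The eigenvalues of $2Q$ are
$$1+A+B,\qquad1-A-B,\qquad A-B-1,\qquad B-A-1 .$$
Since $|\lambda|\le2$, only the first is positive. If $Q(\xi+i\eta)=0$ with $\xi$ real and all $\eta_j>0$, then $\xi$ and $\eta$ are $Q$-orthogonal and $Q(\xi)=Q(\eta)>0$. This would require two positive eigenvalues, so $Q$ is stable.

Finally,
$$Z(u,-v)=\prod_x(1-\partial_{u_x}\partial_{v_x})\,\widehat\Psi(u)\widehat\Psi(-v).$$
The product $\widehat\Psi(u)\widehat\Psi(-v)$ is stable because $\widehat\Psi$ is real. The operator $1-\partial_u\partial_v$ has the stable symbol $(u+\zeta_1)(v+\zeta_2)-1$, and $Z(0,0)=1$.

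(b) By (S3), at all real points,
$$Z\,\partial_{u_x}\partial_{u_y}Z\le\partial_{u_x}Z\,\partial_{u_y}Z,\qquad Z\,\partial_{v_x}\partial_{u_y}Z\ge\partial_{v_x}Z\,\partial_{u_y}Z .$$
At $u=v=0$ this is the first claim.

For (4.1), evaluate the second inequality at $u=\delta_x$, $v=\pm\delta_y$. Note that $0\le\langle n_xa_y\rangle\le m$ and $0\le\langle a_xa_y\rangle\le m^2$. Up to errors $O(m+\langle a_x^*a_y\rangle)$ we therefore have
$$Z=1,\qquad\partial_{v_x}Z=\rho,\qquad\partial_{u_y}Z=\pm\rho,\qquad\partial_{v_x}\partial_{u_y}Z=\pm\langle n_xn_y\rangle .$$
The two signs give (4.1). ∎

Let $f$ be a translate of $f_w$, and put
$$D(f)=a^*(f)-a(f),\qquad\sigma^2=\langle a^*(f)a(f)\rangle-\langle a(f)^2\rangle .$$
We have $\langle[a(f),a^*(f)]\rangle=(1-2\rho)w^{-d}$, so $\|D(f)\Psi\|^2=2\sigma^2+(1-2\rho)w^{-d}$. Also
$$\sigma^2-\gamma_w=-\big\langle(a^*(f)-m)\Psi,\,(a(f)-m)\Psi\big\rangle ,$$
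which is non-negative by Lemma 4.1(b). With the Cauchy–Schwarz inequality we obtain
$$\sigma^2\le2\gamma_w+w^{-d},\qquad\gamma_w\le\|D(f)\Psi\|^2+w^{-d}.\tag{4.2}$$

**Lemma 4.2 (Insertion into a cube).** *We have $\mathbb P\big(\varphi(f)\le m/2\big)\le2\exp\big(-m^2/(100\sigma^2)\big)$.*

*Proof.* **Step 1.** We show that
$$\|e^{t(a(f)-m)}\Psi\|^2\le e^{\sigma^2|t|^2}\qquad\text{for all }t\in\mathbb C.\tag{4.3}$$
Apply (S4) to $q(s,t)=Z(sf,-tf)$. The matrix $A+B$ is positive definite, since otherwise the top-degree part $\det(sA+tB)$ would vanish. After a congruence we may assume $A+B=1$. As $q(0,0)=1$, we get
$$q(s,t)=\det\big(1+G(sA+tB)\big)$$
with $G=C^{-1}$ real symmetric.

Comparing first derivatives at the origin gives $\operatorname{tr}GA=m=-\operatorname{tr}GB$. Since $q(s,s)=1-\sigma^2s^2+O(s^3)$, we also get $2\sigma^2=\operatorname{tr}G^2>0$. The matrices $A$ and $B$ commute, so $sA+tB$ has operator norm at most $\max(|s|,|t|)$.

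For any matrix $Y$, the bound $|1+z|^2\le e^{2\operatorname{Re}z+|z|^2}$ and Schur's inequality give
$$|\det(1+Y)|\le\exp\big(\operatorname{Re}\operatorname{tr}Y+\tfrac12\operatorname{tr}Y^*Y\big).$$
Hence $\|e^{ta(f)}\Psi\|^2=q(t,-\bar t)\le\exp(2m\operatorname{Re}t+\sigma^2|t|^2)$, which is (4.3).

**Step 2.** Fix $X$. The polynomial $t\mapsto\partial^X\widehat\Psi(tf)/\Psi(X)$ has non-negative coefficients, and by (S1) its zeros are real. It therefore equals $\prod_i(1+s_it)$ with $s_i>0$ and $\sum_is_i=\varphi(f)$. Put
$$\Phi_X(t)=e^{-mt}\prod_i(1+s_it).$$
Then (4.3) says that $\mathbb E|\Phi_X(t)|^2\le e^{\sigma^2|t|^2}$.

Suppose that $\varphi(f)\le m/2$, and let $r>0$. Then
$$\log|\Phi_X(re^{i\vartheta})|\le mr(\tfrac12-\cos\vartheta).$$
So the circular mean of $\log^-|\Phi_X|$ is at least $mr(\sqrt3-\pi/3)/(2\pi)\ge mr/10$. Since $\Phi_X(0)=1$, subharmonicity gives the same lower bound for the mean of $\log^+|\Phi_X|$. By convexity, the mean of $1+|\Phi_X|^2$ is at least $e^{mr/5}$.

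Taking expectations,
$$\mathbb P(\varphi(f)\le m/2)\le2e^{\sigma^2r^2-mr/5}.$$
Now choose $r=m/(10\sigma^2)$. ∎

Under (2.2), Lemma 4.2 and (4.2) give, for every translate $f$ of $f_w$,
$$\mathbb P\big(\varphi(f)\le m/2\big)\le2e^{-cw^\alpha},\qquad1\le w\le L.\tag{4.4}$$

### 4.2. Local ratios of the wave function

**Lemma 4.3 (One exchange).** *For every edge $b$ and every integer $\ell\ge2$,*
$$\mathbb P\big(\Psi(X^b)<c\,\ell^{-d-2}\,\Psi(X)\big)\le2e^{-\ell}.$$

*Proof.* Let $U(X)$ be the diagonal part of $H$. The Dyson series for $\Psi=e^{-\tau(H-E)}\Psi$ writes $\Psi(X)$ as an integral over paths $(X_t)_{0\le t\le\tau}$ starting at $X$. A jump is either a hop along an edge or a flip at one site. A path with jump times $t_1<\dots<t_n$ has weight
$$h^{\#\text{flips}}\exp\Big(\tau E-\int_0^\tau U(X_t)\,dt\Big)\Psi(X_\tau)\,dt_1\cdots dt_n .$$
Dividing by $\Psi(X)$ defines a probability measure $\mathbb P^X$.

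Let $B_r$ be the set of sites within distance $r$ of $b$. Let $J$ be the number of jumps involving a site of $B_{\ell-1}$, and let $Q$ be the sum of the corresponding off-diagonal terms of $-H$. Its operator norm is at most $C\ell^d$. Choose $\tau=c\ell^{-d}$ with $\tau\|Q\|\le e^{-1}$. Then
$$\mathbb E\,\mathbb E^X\binom J\ell=\int_{0<t_1<\dots<t_\ell<\tau}\big\langle Qe^{-(t_2-t_1)(H-E)}Q\cdots Q\big\rangle\,dt\le e^{-\ell}.$$
Hence $\mathbb P^X(J<\ell)\ge\frac12$ outside a set of $\mathbb P$-probability at most $2e^{-\ell}$. Fix such an $X$. We may assume $X^b\ne X$.

The edge boundaries of $B_0,\dots,B_{\ell-1}$ are disjoint. So for some $r<\ell$ the following event has $\mathbb P^X$-probability at least $1/(2\ell)$: no hop crosses the boundary of $B_r$, and fewer than $\ell$ jumps occur inside $B_r$.

Given a path in this event and $s\in(0,\tau/\ell)$, construct a path starting at $X^b$ as follows.

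- At time $s$, hop along $b$.
- Move each original jump inside $B_r$ from its time $t$ to the time $\tau/\ell+(1-1/\ell)t$.
- Keep all jumps outside $B_r$.

The new path has the same endpoint, and it determines both $s$ and the old path. The Jacobian is at least $(1-1/\ell)^{\ell-1}\ge e^{-1}$. The two paths agree outside $B_r$, so $\int U\,dt$ changes by at most $C\tau\ell^d\le C$. Integrating over $s$ and over the event gives $\Psi(X^b)\ge c\,\tau\ell^{-2}\,\Psi(X)$. ∎

**Proposition 4.4 (Moments).** *Under the assumptions of Theorem 2.3, $\mathbb E R_A^{\,p}\le C_p$ for all $p\in\mathbb R$ and all $A$ with $|A|\le5$.*

*Proof.* **Step 1.** Let $w\ge2$ and $\operatorname{dist}(x,y)\le dw$. The transposition of $x$ and $y$ is a fixed product of at most $2dw$ edge exchanges. Apply Lemma 4.3 with $\ell=w^3$, and put
$$\kappa=cw^{-3(d+2)}\le1,\qquad\kappa_w=\kappa^{2dw}\ge e^{-Cw\log w},\qquad\mathcal B_{xy}=\{Y:\Psi(Y^{xy})<\kappa_w\Psi(Y)\}.$$
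If $Y\in\mathcal B_{xy}$, there is a first exchange that multiplies $\Psi$ by less than $\kappa$. The configuration $Y'$ just before it satisfies $\Psi(Y)\le\kappa_w^{-1}\Psi(Y')$. For a given position in the product, $Y\mapsto Y'$ is injective. Thus
$$\mathbb P(\mathcal B_{xy})\le4dw\,\kappa_w^{-2}e^{-w^3}\le Ce^{-w^2}.$$

**Step 2.** Let $2\le w\le L$, and let $f$ be the translate of $f_w$ by $x$. If $\varphi(f)>m/2$, some $y\notin X$ in the support of $f$ has $\Psi(X\cup y)>\frac12m_0\Psi(X)$. If also $x\notin X$ and $R_x<\frac12m_0\kappa_w$, then $X\cup y\in\mathcal B_{xy}$. By (4.4),
$$\mathbb P\big(x\notin X,\ R_x<\tfrac12m_0\kappa_w\big)\le2e^{-cw^\alpha}+4m_0^{-2}\sum_{y\in\operatorname{supp}f}\mathbb P(\mathcal B_{xy})\le Ce^{-cw^\alpha}.$$
The eigenvalue equation at $X\triangle x$ gives $h\Psi(X)\le CV\Psi(X\triangle x)$, so $R_x\ge cL^{-d-2}$ always. Since $\alpha>1$, we obtain for $p>0$
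$$\mathbb E[R_x^{-p};\,x\notin X]\le C+C\sum_{w\ge2}e^{Cw\log w-cw^\alpha}+CL^{(d+2)p}e^{-cL^\alpha}\le C_p .$$

**Step 3.** The map $X\mapsto\Lambda\setminus X$ replaces $\mu$ by $-\mu$, preserves $m$, and changes $\gamma_w$ by at most $w^{-d}$. So Step 2 also bounds $\mathbb E[R_x^{-p};\,x\in X]$.

The change of variables $X\mapsto X\triangle x$ gives $\mathbb ER_x^{\,p}=\mathbb ER_x^{\,2-p}$. Hence all moments of $R_x$ are bounded. For larger $A$, use induction and the Cauchy–Schwarz inequality together with
$$R_{A\triangle x}(X)=R_A(X)R_x(X\triangle A),\qquad\mathbb E[g(X\triangle A)]=\mathbb E[gR_A^2].\qquad∎$$

### 4.3. The infrared bound

For a real function $F$ of $X$, put $\nabla_bF(X)=F(X^b)-F(X)$. The ground state representation reads
$$\mathcal E(F):=\langle F\Psi,(H-E)F\Psi\rangle=\sum_b\mathcal E_b+\sum_x\mathcal E_x,$$
where
$$\mathcal E_b=\tfrac12\sum_X\Psi(X)\Psi(X^b)(\nabla_bF(X))^2,\qquad\mathcal E_x=h\,\mathbb E\big[\varphi_x\,(F(X\cup x)-F(X))^2\big].$$
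For $X\ne\Lambda$, let $\nu_z$ be a vacant site nearest to $z$, chosen by a fixed rule, and let $r_z=\operatorname{dist}(z,\nu_z)$. Define
$$\theta_z(X)=F(X\cup\nu_z)-F(X),\qquad\theta_z(\Lambda)=0 .$$
Since $\nu_x=x$ for $x\notin X$, the definition of $a_x$ gives
$$\langle F\Psi,D(f)\Psi\rangle=\sum_xf(x)\,\mathbb E[\varphi_x\theta_x].\tag{4.5}$$

From now on $f=f_w$ and $F=D(f)\Psi/\Psi$. The left side of (4.5) is then $\|D(f)\Psi\|^2$. As $H$ is a sum of bounded one-site and edge terms,
$$\mathcal E(F)=-\tfrac12\big\langle[D(f),[H,D(f)]]\big\rangle\le C\|f\|^2=Cw^{-d}.\tag{4.6}$$
By the Cauchy–Schwarz inequality, (4.5) is at most $\|f\|(\mathcal E(F)/h)^{1/2}$. With (4.2) this yields an a priori bound which does not use (2.2):
$$\gamma_w\le Ch^{-1/2}w^{-d}.\tag{4.7}$$

**Proof of Theorem 2.3.**

**Step 1.** We show that
$$\sum_{\{z,z'\}}\|\theta_z-\theta_{z'}\|_{3/2}^2\le C\mathcal E(F),\qquad\sum_z\|\theta_z\|_{3/2}^2\le Ch^{-1}\mathcal E(F).\tag{4.8}$$
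If $r_z=r\ge1$, the cube with corner $z$ and side $\lceil r/d\rceil$ is full, and $\varphi$ vanishes on it. So (4.4) gives $\mathbb P(r_z=r)\le Ce^{-cr}$.

Let $\{z,z'\}$ be an edge and suppose $r_z=r$. The sites $\nu_z$ and $\nu_{z'}$ are joined by a self-avoiding path in the ball $B$ of radius $r+2$ around $z$. Cut this path at its vacant sites. Consider a piece $y_0,\dots,y_j$ with vacant ends and occupied interior. The configurations
$$(X\cup\{y_0,y_j\})\setminus y_i,\qquad i=j,j-1,\dots,0,$$
lead from $X\cup y_0$ to $X\cup y_j$ by edge exchanges. Each differs from $X$ in at most three sites. Therefore
$$|\theta_z-\theta_{z'}|\le\sum_{A\subset B,\,|A|\le3}\ \sum_{b\subset B}|\nabla_bF(X\triangle A)| .$$

Now $\mathbb E[R_AR_{A\triangle b}(\nabla_bF(X\triangle A))^2]=2\mathcal E_b$. Hölder's inequality with $\frac23=\frac12+\frac1{12}+\frac1{12}$ and Proposition 4.4 give
$$\big\|\mathbf 1\{r_z=r\}\nabla_bF(X\triangle A)\big\|_{3/2}\le(2\mathcal E_b)^{1/2}\,\big\|(R_AR_{A\triangle b})^{-1/2}\big\|_{12}\,\mathbb P(r_z=r)^{1/12}\le Ce^{-cr}\mathcal E_b^{1/2}.$$
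There are at most $C(r+1)^{3d}$ sets $A$. Summing over $r$,
$$\|\theta_z-\theta_{z'}\|_{3/2}\le C\sum_be^{-c\operatorname{dist}(z,b)}\mathcal E_b^{1/2}.$$
The same use of Hölder's inequality, with the weight $R_x$ at $x=\nu_z$, gives
$$\|\theta_z\|_{3/2}\le C\sum_xe^{-c\operatorname{dist}(z,x)}(\mathcal E_x/h)^{1/2}.$$
Young's inequality now yields (4.8).

**Step 2.** Let $\bar\theta=V^{-1}\sum_z\theta_z$. Every function on the torus satisfies
$$|\theta_x-\bar\theta|\le C\sum_{\{z,z'\}}(1+\operatorname{dist}(x,z))^{1-d}\,|\theta_z-\theta_{z'}|.\tag{4.9}$$
To see this, join $x$ to each $y$ by a shortest lattice path that stays within bounded distance of a straight segment, and average over $y$. An edge at distance $r$ from $x$ is used for a fraction at most $C(1+r)^{1-d}$ of the sites $y$.

The function $z\mapsto\sum_xf(x)(1+\operatorname{dist}(x,z))^{1-d}$ is bounded by $C(w+\operatorname{dist}(0,z))^{1-d}$. Since $d\ge3$, its $\ell^2$ norm is at most $Cw^{1-d/2}$. By (4.8) and (4.9),
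$$\sum_xf(x)\|\theta_x-\bar\theta\|_{3/2}\le Cw^{1-d/2}\mathcal E(F)^{1/2},\qquad\|\bar\theta\|_{3/2}\le C(hV)^{-1/2}\mathcal E(F)^{1/2}.$$
Here $hV\ge L^{d-2}\ge w^{d-2}$. Proposition 4.4 gives $\|\varphi_x\|_3\le C$, so (4.5) and (4.6) imply
$$\|D(f)\Psi\|^2\le Cw^{1-d/2}\mathcal E(F)^{1/2}\le Cw^{1-d}.$$
The theorem follows from (4.2). ∎

We also record the compressibility bound. Let $\widetilde N=N-\rho V$ and $D=\sum_x(a_x^*-a_x)$. First-order perturbation theory and the identity $[N,D]=\sum_x(a_x+a_x^*)$ give
$$V\partial_\mu\rho=2\big\langle\widetilde N\Psi,(H-E)^{-1}\widetilde N\Psi\big\rangle,\qquad\langle\widetilde N\Psi,D\Psi\rangle=mV .$$
As in (4.6), $\langle D\Psi,(H-E)D\Psi\rangle\le CV$. The Cauchy–Schwarz inequality gives
$$\partial_\mu\rho\ge c(d,M)\,m^2 .\tag{4.10}$$

In the setting of Theorem 2.2, the density therefore determines $\mu$ uniquely, and $\mu$ is continuous in $h$. Comparison with the energies of the empty and the full configuration shows that $|\mu|\le M(d,\rho)$.

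### 4.4. Limit states

Fix the setting of Theorem 2.1 or of Theorem 2.2. A *limit state* is a local limit $\omega$ of ground states $\Psi_n$ whose parameters converge to some $(\lambda,\mu,h)$ with $h\in[0,1]$. Here $L_n\to\infty$, and $(\lambda_n,\mu_n)$ satisfies the conditions of the theorem with $\delta=\delta_n\to0$. Thus $\mu=0$ and $0\le\lambda\le2$ in the first setting, and $\lambda=-2$ in the second.

Limit states have all the lattice symmetries and satisfy Lemma 4.1(b). By a diagonal argument, limits of limit states are limit states. Let $H$ denote the Hamiltonian with the limiting parameters on the $n$-th torus, and $E$ its lowest eigenvalue. Since the parameters converge,
$$\langle\Psi_n,H\Psi_n\rangle-E=o(V).\tag{4.11}$$
We call $\omega$ *clustering* if $\gamma_w(\omega)\to0$ as $w\to\infty$.

**Proposition 4.5.** *In either setting there are $K_0,m_0,h_0>0$ such that every clustering limit state with $h\le h_0$ has $m\ge2m_0$ and $\gamma_w\le K_0w^{1-d}$ for all $w$.*

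*Proof in the setting of Theorem 2.1.* Put $T^1_x=S^1_x$, $T_x^2=S_x^2$ and $T^3_x=(-1)^xS^3_x$. Then
$$H=-\sum_{\{x,y\}}\sum_{i=1}^3J_iT^i_xT^i_y-2h\sum_xT^1_x,\qquad J=(2,2,\lambda).$$
Gaussian domination [DLS, Sections 4 and 6] (see also [KLS1, BU]) states at zero temperature that
$$H-2T^i(\Delta v)+\|\nabla v\|^2\ge E\qquad\text{for all }v:\Lambda\to\mathbb R\text{ and }i=1,2.\tag{4.12}$$
Here $T^i(u)=\sum_xu(x)T_x^i$, $\Delta$ is the graph Laplacian, and $\|\nabla v\|^2=\sum_{\{x,y\}}(v_x-v_y)^2$. The result applies because $\lambda\ge0$ and because $S^1,S^2,iS^3$ are real in a suitable basis, in which the field is a real one-site term. For $\lambda=2$ and $h=0$, (4.12) also holds for $i=3$, by symmetry.

The states $\Psi_n$ need not be reflection positive. We use only (4.11) and the operator inequality (4.12).

**Step 1.** Let $v$ be real and finitely supported on $\mathbb Z^d$, and let $A=T^i(\Delta v)$. We claim that
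$$\omega(A^2)^2\le\tfrac18\|\nabla v\|^2\,\omega([A,[H,A]]).\tag{4.13}$$
Place $\ell\ge c(v)V$ even translates $v_j$ of $v$ in the torus, with supports at mutual distance at least $5$. Let $A_j=T^i(\Delta v_j)$. For $\eta,\tau\in\mathbb R$ and $s\in\{\pm1\}^\ell$ put
$$Y_s=\prod_j\frac{\cos\eta A_j+s_j\sin\eta A_j}{\sqrt2},\qquad\text{so that}\quad\sum_sY_s^2=1 .$$
Evaluate (4.12), with the function $\eta\tau\sum_js_jv_j$, in the vector $Y_s\Psi_n$, and sum over $s$. No term of $H$ meets two of the $A_j$. Hence
$$\sum_sY_sHY_s=H+\sum_j\Big(\tfrac12e^{i\eta A_j}He^{-i\eta A_j}+\tfrac12e^{-i\eta A_j}He^{i\eta A_j}-H\Big).$$
Moreover $\sum_ss_jY_sA_jY_s=A_j\sin2\eta A_j$.

Divide by $\ell$ and let $n\to\infty$, using (4.11). Then divide by $\eta^2$ and let $\eta\to0$. We obtain
$$\tfrac12\omega([A,[H,A]])-4\tau\,\omega(A^2)+\tau^2\|\nabla v\|^2\ge0\qquad\text{for all }\tau,$$
which gives (4.13).

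**Step 2.** Let $dk$ be normalised Lebesgue measure on $[-\pi,\pi)^d$, and put
$$\xi(k)=\frac1d\sum_j\cos k_j,\qquad\varepsilon(k)=2d(1-\xi(k)).$$
Write $\omega(T_0^iT_x^i)=\int e^{ik\cdot x}\,\varsigma_i(dk)$ with an even positive measure $\varsigma_i$. Likewise
$$\omega([T^i(u),[H,T^i(u)]])=\int|\hat u|^2c_i\,dk$$
with an even continuous function $c_i$, bounded in terms of $d$.

By (4.13), for every $y>0$,
$$\int|\hat v|^2\varepsilon^2\,d\varsigma_i\le\frac12\int|\hat v|^2\Big(y\,\varepsilon^2c_i+\frac{\varepsilon}{8y}\Big)dk .$$
The functions $|\hat v|^2$ are uniformly dense in the even non-negative continuous functions. So this is an inequality between measures. Optimising over rational $y$ gives
$$\varsigma_i=\varsigma_i(\{0\})\,\delta_0+g_i\,dk,\qquad0\le g_i\le\sqrt{c_i/(8\varepsilon)} .\tag{4.14}$$

We have
$$\gamma_w+m^2=\int|\hat f_w|^2\,d(\varsigma_1+\varsigma_2)+(\rho-\tfrac12)w^{-d}.$$
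Clustering therefore means that $(\varsigma_1+\varsigma_2)(\{0\})=m^2$. Splitting the integral at $|k|=1/w$, we conclude that, uniformly in $h\in[0,1]$,
$$\gamma_w\le C\int|\hat f_w|^2|k|^{-1}dk+w^{-d}\le K_0w^{1-d}.\tag{4.15}$$

**Step 3.** Let $h=0$, and let $t_i=\omega(T^i_xT^i_y)$ for an edge $\{x,y\}$. The spin commutation relations give, for $\{i,j,l\}=\{1,2,3\}$,
$$c_i=2d\big[J_jt_j+J_lt_l+\xi\,(J_jt_l+J_lt_j)\big].$$
By (4.11) and comparison with the state polarised along the first axis, $\sum_iJ_it_i\ge\frac12$.

We use the sum rule $t_i=\int\xi\,d\varsigma_i$ and the bound
$$I_d:=\int\xi_+\sqrt{\frac{1+\xi}{1-\xi}}\,dk\le0.35 .$$
Indeed $I_3\approx0.3499$ [KLS1, BU]. The integrand is a convex function of $\xi$, so Jensen's inequality, applied to averages over three coordinates, gives $I_d\le I_3$.

*The case $\lambda<2$.* Rotating each spin by $(-1)^x\pi/2$ about the first axis exchanges $t_2$ and $t_3$. By (4.11) this cannot lower the energy density, so $t_3\le t_2$. In the same way $t_3\le t_1$. Hence $t:=t_1+t_2\ge\frac16$, and $c_1+c_2\le8dt(1+\xi)$ wherever $\xi\ge0$. By (4.14) and the Cauchy–Schwarz inequality,
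$$t\le m^2+I_d\sqrt t .$$
Therefore $m^2\ge0.02$.

*The case $\lambda=2$.* Now $t:=t_1+t_2+t_3\ge\frac14$ and $c_1+c_2+c_3=8dt(1+\xi)$. Hence
$$t\le m^2+\varsigma_3(\{0\})+I_d\sqrt{3t/2},$$
and so $m^2+\varsigma_3(\{0\})\ge0.03$. It remains to exclude that the order lies entirely along the third axis. For odd $x$, (4.1) gives
$$\omega(T^3_0T^3_x)\le\rho^2-\omega(n_0n_x)\le C\big(m+\omega(a_0^*a_x)\big).$$
Let $|x|\to\infty$. By (4.14) and the Riemann–Lebesgue lemma, $\varsigma_3(\{0\})\le C(m+m^2)$.

In both cases $m\ge3m_0$ for an absolute constant $m_0>0$.

**Step 4.** Suppose there were clustering limit states with $h\to0$ and $m<2m_0$. A subsequence would converge to a limit state with $h=0$, which is clustering by (4.15). This contradicts Step 3, so a suitable $h_0$ exists. ∎

*Proof in the setting of Theorem 2.2.* For $\lambda=-2$, the term of $H$ belonging to an edge $\{x,y\}$ is $\frac12-W_{xy}$, where
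$$W_{xy}=1-n_x(1-n_y)-n_y(1-n_x)+a_x^*a_y+a_y^*a_x$$
is the unitary that exchanges the two sites. A suitable product state minimises all edge terms and all one-site terms simultaneously. By (4.11), $\omega(W_{xy})=1$ on every edge.

Consequently $\omega$ is invariant under finite permutations, and $\omega(W_{xy})=1$ for all $x\ne y$. Thus $\omega(a_x^*a_y)=\rho-\omega(n_xn_y)$ does not depend on the pair $x\ne y$. By clustering it equals $m^2$, so $\gamma_w\le w^{-d}$. Finally, (4.1) gives $\rho(1-\rho)\le m^2+C(m+m^2)$, which bounds $m$ from below. ∎

### 4.5. The continuity argument

**Proof of Theorems 2.1 and 2.2.** Take $K_0,m_0,h_0$ from Proposition 4.5. Let $C_1$ be the constant of Theorem 2.3 for $\alpha=\frac32$ and $K=2K_0$, with $M=1$ in the first setting and $M=M(d,\rho)$ in the second. Enlarge $C_1$ so that it exceeds the constant $Ch_0^{-1/2}$ in (4.7).

Consider the following two conditions on a finite torus.

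- **(A)** $m\ge m_0$, and $\gamma_w\le2K_0w^{-3/2}$ for all $w\le L$.
- **(B)** $\gamma_w\le C_1w^{1-d}$ for all $w\le L$.

By Theorem 2.3, (A) implies (B) when $h\ge L^{-2}$.

We claim that, for $\delta$ small, $L_0$ large and $h\le h_0$, condition (B) implies (A) with strict inequalities. Since $d-1>\frac32$, there is $w_*$ such that $C_1w^{1-d}<2K_0w^{-3/2}$ for all $w>w_*$. If the claim failed along a sequence with $\delta_n\to0$ and $L_n\to\infty$, a subsequence would converge to a limit state. This state is clustering by (B). It would have $m\le m_0$, or $\gamma_w\ge2K_0w^{-3/2}$ for some $w\le w_*$. Both alternatives contradict Proposition 4.5.

Now fix $L\ge L_0$, where $L_0^{-2}\le h_0$. Fix also $\lambda$, and either $\mu$ or $\rho$. The ground state depends continuously on $h\in[L^{-2},h_0]$.

The set of $h$ in this interval for which (B) holds is closed, and it contains $h_0$ by (4.7). It is also relatively open: at each of its points (A) holds strictly, so (A), and hence (B), holds nearby. It is therefore the whole interval, which proves (2.1).

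The last assertion of Theorem 2.1 follows from (4.10), because $\rho=\frac12$ at $\mu=0$ by particle–hole symmetry. ∎

**Proof of Corollary 2.4.** Take $h=L^{-2}$, and choose $\mu_L$ so that the density is $\rho$. Along a subsequence, $\mu_L\to\mu$ and the ground states converge locally to a translation invariant state.

This state minimises the energy density of (1.1) with parameters $(\lambda,\mu,0)$. In particular it does so among translation invariant states of density $\rho$. By Lemma 4.1(b) and (2.1), its two-point function is at least $m_0^2$ everywhere.

Averaging over the gauge transformations $a_x\mapsto e^{i\vartheta}a_x$ preserves the energy density, the particle density and the two-point function. The averaged state is $\omega$. ∎
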